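\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] {#1} \end{enumerate}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\g}{\mathfrak g}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\ep}{\epsilon}
\newcommand{\Ad}{\mathrm{Ad}}
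\newcommand{\ad}{\mathrm{ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\hyp}{\mathrm{hyp}}
\newcommand{\sig}{\mathrm{sig}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\re}{\mathrm{Re}\,}

\begin{document}

\title[Functoriality and unitarity]{Quaternionic Springer sheaves and unitarity under Langlands functoriality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Langlands functoriality preserves unitarity, provided that a certain local L-function has no pole in $[1,\infty)$. The representation being transferred may be any unitary one, and the homomorphism of L-groups may involve an Arthur $\SL_2$. If there is no Arthur $\SL_2$ and no pole in $[0,\infty)$, unitarity also descends. We prove this for unipotent representations of adjoint $p$-adic groups of all types, and for the Hecke algebra modules attached to arbitrary enhanced L-parameters of semisimple groups. As a consequence, unitary modules for the centralizer of an Arthur parameter give rise to complementary series for its packet.

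The proof rests on the action of $\SU(2)$ on the nilpotent cone that comes from Nahm's equations. It gives the sheaves in the generalized Springer correspondence a canonical real structure. This structure detects unitarity, and it is preserved by restriction and by certain vanishing cycle functors.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Two subjects meet in this paper: sheaves on the nilpotent cone of a complex group, and unitary representations of $p$-adic groups. The representations provide the motivation, so we describe them first.

Aubert, Moussaoui and Solleveld \cite{AMS1} showed that enhanced L-parameters are governed by generalized Springer correspondences for centralizers of the image of the Weil group. In \cite{AMS2,AMS3} they attached to each such parameter an irreducible module of a twisted graded Hecke algebra. The aim is to read off the representation theory of a $p$-adic group from its parameters. This works well for temperedness and square-integrability. Unitarity is much harder. We ask how it behaves under the most basic operation on parameters, composition with a homomorphism of L-groups.

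It is not preserved in general. The spherical representation of $\mathrm{PGL}_2(F)$ with Satake parameter $\mathrm{diag}(q^t,q^{-t})$, $0\le t<1/2$, is unitary, but its symmetric square lift is unitary only for $t\le 1/4$. The value $t=1/4$ is the one at which the L-function of $\Sym^4=\mf{sl}_3/\mf{sl}_2$ has a pole at $s=1$. Our main result says that such poles are the only obstruction, for all groups and all homomorphisms.

Let $F$ be a $p$-adic field with Weil group $\mathbf W_F$. Let $\mc H$ and $\mc G$ be products of absolutely simple, adjoint, unramified $F$-groups. Lusztig \cite{Lus4} parametrized the unipotent representations $\pi(\phi,\rho)$ of their inner twists by enhanced unramified L-parameters. Let
\[
\eta:{}^L\mc H\times \SL_2(\C)\to{}^L\mc G
\]
be an unramified L-homomorphism which is bounded on $\mathbf W_F$ and has finite kernel on $\mc H^\vee$. Write $\mathrm{Lie}(\mc G^\vee)/\mathrm{Lie}(\mc H^\vee)=\bigoplus_b U_b\boxtimes\Sym^b$ as a representation of ${}^L\mc H\times\SL_2(\C)$. For an L-parameter $\phi$ of $\mc H$ we put
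\[
L(s,\phi,\eta)=\prod\nolimits_b L(s+b/2,U_b\circ\phi).
\]
When $\eta$ is trivial on $\SL_2(\C)$, the \emph{lifts} of $\pi(\phi,\rho')$ are the $\pi(\eta\circ\phi,\rho)$ such that the pullback of $\rho$ contains $\rho'$. In general they are defined with vanishing cycles (Definition \ref{def:lift}), like the microlocal Arthur packets of \cite{ABV,Vog2,CFMMX}.

\begin{thmintro}\label{thm:A} (See Theorem \ref{thm:main} and Section \ref{sec:padic}) \\
Let $\pi=\pi(\phi,\rho')$ be a unipotent representation of an inner twist of $\mc H$.
\enuma{
\item Suppose that $L(s,\phi,\eta)$ has no pole in $[1,\infty)$. If $\pi$ is unitary, then so are all its lifts.
\item Suppose that $\eta$ is trivial on $\SL_2(\C)$ and that $L(s,\phi,\eta)$ has no pole in $[0,\infty)$. If $\pi$ has a lift and all its lifts are unitary, then $\pi$ is unitary.
}
\end{thmintro}

The shape of this statement is familiar from real groups. There cohomological induction preserves unitarity in one range of parameters, and also detects it in a smaller range \cite{Vog1}. For $p$-adic groups the known correspondences of this kind are parabolic induction, and the equivalences of Barbasch--Moy \cite{BM1,BM2} and Barbasch--Ciubotaru \cite{BC2}, which come from isomorphisms of graded Hecke algebras. In Theorem \ref{thm:A} the two groups may have different ranks and unrelated Hecke algebras.

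For tempered $\phi$ the hypothesis of part (a) is automatic, and one obtains the unitarity of microlocal Arthur packets, as predicted in \cite{Art1,Vog2}. For real groups that was proved in \cite{AIMV}. For classical $p$-adic groups the endoscopic packets are unitary by \cite{Art2}, and they are compared with the microlocal ones in \cite{CO,CHL}. The substance of Theorem \ref{thm:A} lies beyond the tempered case: $\pi$ is not required to be of Arthur type, nor to be understood at all. One consequence is a general source of complementary series.

\begin{thmintro}\label{thm:B} (See Corollary \ref{cor:compl}) \\
Let $\psi$ be an unramified Arthur parameter for $\mc G$, with connected centralizer $Z$. Write the Lie algebra of the centralizer of $\psi(\mathbf W_F)$ as $\bigoplus_{a,b}\Sym^a\otimes\Sym^b\otimes U_{ab}$. Let $\nu\in\mathrm{Lie}(Z)$ be hyperbolic, with all eigenvalues on $U_{ab}$ smaller than $a+b+2$ whenever $(a,b)\ne(0,0)$. Then every unitary module with central character $\nu$ of a graded Hecke algebra of $Z$ lifts to unitary representations of inner twists of $\mc G$.
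\end{thmintro}

That the centralizer controls complementary series was discovered for generic and spherical representations, by case-by-case calculations \cite{Bar,LMT,Ciu,BC1}. The exceptions found in \cite{Ciu,BC1} show that some bound on $\nu$ is needed. For classical groups, \cite{AtMi} determines the unitary representations of good parity and some of their deformations. Theorem \ref{thm:B} applies uniformly, to all types and to non-generic representations.

Theorem \ref{thm:A} is derived from a statement about complex groups, which does not see ramification. It therefore also holds for the modules attached in \cite{AMS2,AMS3} to arbitrary enhanced L-parameters (Proposition \ref{prop:ram}). For ramified parameters this remains a statement on the Galois side, unless a local Langlands correspondence that respects unitarity is available. We do not construct such a correspondence, and we do not classify the unitary dual.\\

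We turn to the geometry. Let $G$ be a connected complex reductive group with nilpotent cone $\cN$. Kronheimer \cite{Kro} identified $\cN$ with a space of solutions of Nahm's equations, on which $\SU(2)$ acts. Rotation by $\pi$ about a suitable axis is the antiholomorphic map $v\mapsto v^\dagger$. Hence equivariant perverse sheaves on $\cN$ have a canonical compatibility with this map, and we call complexes with that compatibility \emph{quaternionic}. A relation between this $\SU(2)$-action and Hecke algebras was suggested in \cite{AtBi}.

\begin{thmintro}\label{thm:C} (See Theorems \ref{thm:theta} and \ref{thm:crit})
\enuma{
\item Let $H\times\SL_2(\C)\to G$ be a homomorphism with finite kernel on $H$. Take vanishing cycles for the linear form given by the nilpotent element of $\SL_2(\C)$, and restrict to the nilpotent cone of $H$. This sends quaternionic complexes to quaternionic complexes.
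\item An irreducible module with real central character of a graded Hecke algebra of $G$ is unitary if and only if its perverse sheaf occurs with just one sign in the hyperbolic restrictions of quaternionic complexes.
}
\end{thmintro}

Part (b) is modelled on the unitarity criteria for real groups in \cite{ALTV,DaVi}. As there, we compare the invariant form with an auxiliary one, which for Hecke algebras was introduced in \cite{BC3}. The condition on the L-function says that the functor in (a) commutes with hyperbolic restriction, and this is how Theorem \ref{thm:A} follows.

\section{Graded Hecke algebras and their star operations}
\label{sec:hecke}

Let $G$ be a connected complex reductive group with Lie algebra $\g$ and nilpotent cone $\cN$. Fix a maximal compact subgroup $G_c$ and put $\mf p=i\,\mathrm{Lie}(G_c)$. Let $v\mapsto v^\dagger$ be the conjugate-linear map of $\g$ that fixes $\mf p$. Let $\langle\,,\rangle$ be an invariant bilinear form on $\g$ which is positive definite on $\mf p$.

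A \emph{triple} is a homomorphism $X:\mf{sl}_2\to\g$ that commutes with $\dagger$. We write $e_X,h_X,f_X$ for the images of the standard basis, and we use the letter $X$ also for the homomorphism $\SL_2(\C)\to G$. Every nilpotent orbit contains $e_X$ for a triple $X$, which is unique up to $G_c$. Let $Z(X)$ be the centralizer of $X$, put $A(e_X)=\pi_0(Z(X))$, and let $S_X=e_X+\g^{f_X}$ be the Slodowy slice.

Sheaves have complex coefficients. On $\cN$ we normalize $\IC(O,\mc F)$ so that it equals $\mc F$, in degree $0$, on $O$. We let $z\in\C^\times$ act on $\g$ by $z^2$, and $r\in H^2_{\C^\times}(\mathrm{pt})$ is the standard generator.

Let $\mf t=[L,\mc C,\mc E]$ be a cuspidal support, with $\mc C$ a nilpotent orbit of the Levi subgroup $L$. Choose a parabolic subgroup $LU$. Let $K_{\mf t}$ be the direct image on $\cN$ of the local system defined by $\mc E$ on $G\times^{LU}(\mc C+\mf u)$. This variety has even dimension $n$. We use the following known facts.
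\begin{itemize}
\item $K_{\mf t}$ is a direct sum of complexes $\IC(O,\mc F)[-2d_O]$, where $2d_O=n-\dim O$. Each irreducible equivariant $(O,\mc F)$ appears for exactly one $\mf t$ \cite{Lus1}. The stalks of $\IC(O,\mc F)$ vanish in odd degrees \cite[Theorem 24.8]{Lus2}.
\item An invariant metric on the clean local system $\mc E$ gives a perfect Hermitian pairing $K_{\mf t}\otimes\overline{K_{\mf t}}\to\omega_\cN[-2n]$. On the summands with support $\overline O$ it is $(-1)^{d_O}$ times a pairing that comes from a positive metric on $O$. This is the Hodge--Riemann relation \cite[Th\'eor\`eme 5.3.1]{Sai}, since the multiplicity spaces are top cohomology groups of fibres and so have type $(d_O,d_O)$.
\item $\mathrm{End}^*_{G\times\C^\times}(K_{\mf t})$ is a graded Hecke algebra $\HH_{\mf t}$, see \cite{Lus3} and \cite[Theorem 2.2]{Sol1}.
\end{itemize}
The algebra $\HH_{\mf t}$ is the tensor product of $\C[W]$, in degree $0$, and the polynomial algebra on $\mf a^*\oplus\C r$, with generators in degree $2$. Here $W=N_G(L)/L$ is a Weyl group, and $\mf a^*=X^*(L)\otimes\C$ acts on $K_{\mf t}$ through Chern classes. The element $r$ is central, and for simple roots $\alpha$
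\begin{equation}\label{eq:cross}
s_\alpha\xi-s_\alpha(\xi)s_\alpha=c_\alpha r\,\xi(\alpha^\vee),\qquad \xi\in\mf a^*,\ c_\alpha\in\R\setminus\{0\}.
\end{equation}
Let $\bullet$ be the conjugate-linear anti-automorphism that fixes $r$ and $X^*(L)$ and inverts the elements of $W$. Let $\theta$ be the automorphism that fixes $r$ and $W$ and sends $\xi$ to $-w_0\,w_0(\xi)\,w_0$, where $w_0$ is the longest element. The usual star operation \cite{BM2} is $*=\bullet\circ\theta$. A module is \emph{unitary} if it has a positive definite $*$-invariant Hermitian form. We put $K=\bigoplus_{\mf t}K_{\mf t}$ and $\HH(G)=\bigoplus_{\mf t}\HH_{\mf t}$.

\begin{lem}\label{lem:rigid}
Let $\sigma$ be a graded automorphism of $\HH_{\mf t}$ that fixes $r$. Each of the following conditions implies that $\sigma$ is the identity.
\enuma{
\item $\sigma$ fixes $\mf a^*$ pointwise.
\item $\sigma$ fixes $W$ and $(\mf a^*)^W$ pointwise, and it is the identity modulo $r$.
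}
\end{lem}
\begin{proof}
(a) By \eqref{eq:cross}, $a=\sigma(s_\alpha)-s_\alpha\in\C[W]$ satisfies $a\xi=s_\alpha(\xi)a$ for all $\xi$. Reduction modulo $r$ shows that $a\in\C s_\alpha$, and then $c_\alpha\neq0$ forces $a=0$.\\
(b) Write $\sigma(\xi)=\xi+r\sum_w b_w(\xi)w$. By \eqref{eq:cross}, $b_{vwv^{-1}}(v\xi)=b_w(\xi)$ for $v\in W$. In particular $b_1$ is $W$-invariant, hence zero, and $b_w(w\xi)=b_w(\xi)$. As the $\sigma(\xi)$ commute,
\[
b_w(\xi')(\xi-w\xi)=b_w(\xi)(\xi'-w\xi').
\]
If $b_w\ne0$, then $w$ is a reflection and $b_w(w\xi)=-b_w(\xi)$, a contradiction.
\end{proof}

Real Chern classes are self-adjoint for the pairing on $K_{\mf t}$. By Lemma \ref{lem:rigid}.a, the adjoint with respect to that pairing is therefore $\bullet$.

A \emph{real parameter} $(h,x,\rho)$ consists of $x=e_X$ for a triple $X$, an element $h=h_X+\nu$ with $\nu\in\mf p\cap\mathrm{Lie}\,Z(X)$, and $\rho\in\Irr(A_x)$. Here $G_0=Z_G(h)$ and $A_x=\pi_0(Z(X)\cap G_0)$. We let $\g_k$ be the $k$-eigenspace of $\ad(h)$. For fixed $h$, the pairs $(x,\rho)$ up to $G_0$ correspond to the simple $G_0$-equivariant perverse sheaves on $\g_2$.

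Let $T\subset G\times\C^\times$ be the smallest torus whose Lie algebra contains $t_0=(-h,1)$. The weight of $t_0$ on $\g_k$ is $2-k$, so $\g^T=\g_2$. For $\cA\in D^b_{G\times\C^\times}(\cN)$ and $S=S_X$ we put
\[
\LL(\cA)=\mathrm{im}\Big(H^*_{T,\{x\}}(S,\cA)_{t_0}\to H^*_T(\cA_x)_{t_0}\Big),
\]
where the subscript means specialization of $H_T^*(\mathrm{pt})$ at $t_0$. This space is $\Z/2\Z$-graded. By the localization theorem, $\LL(K)$ is the multiplicity space of the orbit $G_0x$ in Lusztig's localization of $K$ to $\g_2$. Hence
\[
L(h,x,\rho)=\mathrm{Hom}_{A_x}(\rho,\LL(K))
\]
is an irreducible $\HH(G)$-module on which $r$ acts by $1$. Two such modules are isomorphic only if their parameters are conjugate, and all irreducible modules with $r=1$ and real central character arise. For this see \cite[II, \S8 and \S10]{Lus3} and \cite[\S3]{Sol2}. Other conventions differ by the sign of $r$, by complex conjugation or by the Iwahori--Matsumoto involution. None of these affects unitarity.

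\section{Nahm's equations and Slodowy slices}
\label{sec:nahm}

Let $J_1,J_2,J_3$ be the Hermitian matrices with $2J_1=\mathrm{diag}(1,-1)$ and $J_2+iJ_3=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. We identify $N\in\mf p^3$ with the linear map $\mf{sl}_2\to\g$, $J_a\mapsto N_a$. An element $\sigma\in\SU(2)$ acts on $\mf p^3$ by $N\mapsto N\circ\Ad(\sigma)^{-1}$. Nahm's equations are
\[
\dot N_a=i[N_b,N_c]\qquad\text{for $(a,b,c)$ a cyclic permutation of $(1,2,3)$.}
\]
In terms of $\alpha=N_1$ and $\beta=N_2+iN_3$ they read
\begin{equation}\label{eq:nahm}
\dot\beta=-[\alpha,\beta],\qquad \dot\alpha=-\tfrac12[\beta,\beta^\dagger].
\end{equation}
For a triple $X$, let $\cM_X$ be the set of solutions on $(0,\infty)$ such that $tN(t)\to X$ as $t\to0$ and $tN(t)$ stays bounded as $t\to\infty$. The central components of such solutions vanish.

In the variable $\log t$, the function $tN$ is a trajectory of a polynomial gradient field whose zeros are the triples. The linearization at $X$ is symmetric. On the part coming from $\Sym^n\subset\g$ its eigenvalues are among $1+n/2$, $0$ and $-n/2$, and its kernel is tangent to $G_c\cdot X$. Thus the solutions with $tN\to X$ form the unstable manifold $\mc U$ of $X$, and on $\mc U$
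\begin{equation}\label{eq:bounded}
N(t)=X/t+O(1)\quad\text{as } t\to0,\text{ locally uniformly.}
\end{equation}
We give $\cM_X\subset\mc U$ the induced topology.

\begin{lem}\label{lem:normal}
For $N\in\cM_X$ there are unique $\kappa(N)\in S_X$ and $g:(0,\infty)\to G$, with $g(t)\to1$ as $t\to0$, such that $u=g\,t^{-X_1}$ satisfies
\[
\dot u=-\alpha u,\qquad \beta=\Ad(u)\kappa(N).
\]
Both $\kappa(N)$ and $g(1)$ are continuous in $N$, and $g(t)=1+o(t^{1/2})$.
\end{lem}
\begin{proof}
In this proof $\g$ is graded by $h_X$. The equation for $u$ reads $t\dot g=-t\alpha g+gX_1$. Together with the equation for $tN$ it is an autonomous system with a zero at $(X,1)$. The linearization is block triangular, with $-\ad X_1$ as second block. So the strong unstable manifold of this system submerges onto $\mc U$. Hence solutions with $g\to1$ exist, and locally they can be chosen continuously in $N$. Two of them differ by $u\mapsto uv$ with $v\in\exp(\g_{<0})$.

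By \eqref{eq:nahm}, $\Ad(u)^{-1}\beta$ is constant. It lies in $e_X+\g_{\le1}$, because $t\beta\to e_X$. The action map $\exp(\g_{<0})\times S_X\to e_X+\g_{\le1}$ is an isomorphism \cite[Lemma 2.1]{GaGi}. This gives existence, uniqueness and continuity.

The only positive eigenvalue below $1$ is $1/2$, with eigenspace $\g_{-1}$. Thus $g=1+t^{1/2}\zeta+o(t^{1/2})$ with $\zeta\in\g_{-1}$. Both $t\beta$ and $\Ad(g)^{-1}t\beta$ are $e_X+O(t)$. So $[\zeta,e_X]=0$, whence $\zeta=0$.
\end{proof}

A bounded trajectory $tN$ converges to a triple $X'$ as $t\to\infty$. Kronheimer \cite[Theorem 1]{Kro} proved that $\kappa$ maps the solutions for which $X'$ lies in a given $G_c$-orbit bijectively onto $S_X\cap G e_{X'}$. We need to know that the strata fit together.

\begin{prop}\label{prop:homeo}
The map $\kappa:\cM_X\to S_X\cap\cN$ is a homeomorphism.
\end{prop}
\begin{proof}
First we show that $\cM_X$ is closed in $\mc U$. Put $y=|N|^2$. The equations give $\ddot y=6|\dot N|^2$, so $y$ is convex, and for $N\in\cM_X$ it is non-increasing. The conjugacy class of $\beta(t)$ is constant and $\beta(t)\to0$, so $\beta$ is nilpotent. The same holds for all rotations of $N$. These properties pass to limits, so a limit is a solution on all of $(0,\infty)$.

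On the closed cone in $\mf p^3$ where all rotations of $\beta$ are nilpotent, the commutators $[N_b,N_c]$ vanish simultaneously only at $0$. So a limit satisfies $\ddot y\ge\delta y^2$ for some $\delta>0$. Then $y$ and $\dot y$ tend to $0$, and integration gives $\dot y^2\ge\frac23\delta y^3$. Hence $y=O(t^{-2})$, as required.

The rescalings $N(t)\mapsto cN(ct)$ act on $\cM_X$. By closedness, the complement of $X/t$ is compact modulo rescaling. Under $\kappa$ the rescalings become the standard contraction of $S_X$. So $\kappa$ is a proper continuous bijection.
\end{proof}

Let $Y$ be a triple that commutes with $X$. We let $\sigma\in\SU(2)$ act on $\cM_X$ by
\begin{equation}\label{eq:twisted}
N\mapsto\Ad\big(X(\sigma)Y(\sigma)\big)\circ N\circ\Ad(\sigma)^{-1}.
\end{equation}
This preserves the $G_c$-orbit of $X'$, hence the nilpotent orbit of $\kappa(N)$. Consider the quadratic form
\[
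m_N(v)=\lim\nolimits_{t\to0}\langle N(t)(v),Y(v)\rangle
\]
on the real span of the $J_a$, and put $m_a=m_N(J_a)$. The map $N\mapsto m_N$ is $\SU(2)$-equivariant.

\begin{lem}\label{lem:flows}
\enuma{
\item The limit $m_N$ exists and is continuous in $N$. Moreover $m_2+m_3=\re\langle\kappa(N),f_Y\rangle$ and $m_2-m_3=\re\langle\kappa(N),e_Y\rangle$.
\item For each cyclic $(a,b,c)$ there is a continuous flow $\varphi^a_s$ on $\cM_X$ which preserves the orbit of $\kappa(N)$, multiplies $m_b\pm m_c$ by $e^{\pm s}$, and along which $m_a$ is non-decreasing.
}
\end{lem}
\begin{proof}
(a) Write $N=X/t+B$. As $X$ and $Y$ commute, the derivative of $\langle N_a,Y(v)\rangle$ is $\langle i[B_b,B_c],Y(v)\rangle$. By \eqref{eq:bounded} this is locally uniformly bounded, which gives the first claim. The function $g\mapsto\langle\Ad(g)e_X,Y(v)\rangle$ vanishes to second order at $1$. With Lemma \ref{lem:normal} it follows that $\langle\beta(t),Y(v)\rangle\to\langle\kappa(N),Y(v)\rangle$, and the two formulas result.\\
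(b) By rotation it suffices to treat $a=1$. Let $\varphi^1_s$ correspond under $\kappa$ to $\Ad(z)$, where $z=\exp(sY_1)$. By (a), only the monotonicity remains. We use Donaldson's convexity argument \cite{Don}.

Let $s>0$, $N'=\varphi^1_s(N)$ and $x=\kappa(N)$. Consider the paths $G_cu(t)$ and $G_cu'(t)z$ in the symmetric space $G_c\backslash G$. By \eqref{eq:nahm}, the acceleration of each is the gradient of the geodesically convex function $G_cu\mapsto\frac14|\Ad(u)x|^2$. Hence their distance $d(t)$ is convex. As $|\dot d|\le|\alpha|+|\alpha'|\to0$ for $t\to\infty$, it is non-increasing. Write
\[
u'zu^{-1}=g'zg^{-1}=k\exp\xi\qquad\text{with } k\in G_c,\ \xi\in\mf p.
\]
Then $d=|\xi|$ and
\[
0\ge d\,\dot d=\langle\alpha,\xi\rangle-\langle\alpha',\Ad(k)\xi\rangle.
\]
By Lemma \ref{lem:normal}, $k-1$ and $\xi-sY_1$ are $o(t^{1/2})$. The poles of $\alpha$ and $\alpha'$ contribute $t^{-1}\langle X_1,\xi-\Ad(k)\xi\rangle$. This tends to $0$, because the pairing vanishes to second order at $(k,\xi)=(1,sY_1)$. In the limit $t\to0$ we obtain $s(m_1(N)-m_1(N'))\le0$.
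\end{proof}

\section{Quaternionic sheaves on the nilpotent cone}
\label{sec:quat}

Let $W_\R=\C^\times\cup\C^\times j$, with $j^2=-1$ and $jzj^{-1}=\bar z$. Let $\ep$ be its sign character. We form the Lie group $\bG=G\rtimes W_\R$, where $\C^\times$ centralizes $G$ and $j$ acts as the Cartan involution. It acts on $\g$, with $j$ acting as $\dagger$. We call the elements of the non-neutral component \emph{antiholomorphic}.

Put $n_0=\exp(i\pi J_2)=\left(\begin{smallmatrix}0&i\\i&0\end{smallmatrix}\right)$. A triple $X$ gives a homomorphism
\[
w_X:W_\R\to\bG,\qquad z\mapsto(z^{-h_X},z),\quad j\mapsto\tau_X:=(X(n_0),j).
\]
Its image fixes $e_X$, preserves $S_X$ and commutes with $Z(X)\cap G_c$. So the component group of the stabilizer of $e_X$ in $\bG$ is $A(e_X)\times\langle\tau_X\rangle$, where $\tau_X$ has order two.

\begin{defn}
An object $\cA\in D^b_{\bG}(\cN)$ is \emph{quaternionic} if, for every triple $X$, the element $\tau_X$ acts trivially on the cohomology of the stalk of $\cA$ at $e_X$.
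\end{defn}

Every $G$-equivariant local system $\mc F$ on a nilpotent orbit has a unique quaternionic structure. We always endow $\IC(O,\mc F)$ and $K$ with the resulting $\bG$-equivariant structures. The quaternionic objects form a thick triangulated subcategory, generated by the extensions by zero of such local systems.

\begin{prop}\label{prop:quat}
\enuma{
\item The complexes $\IC(O,\mc F)$ are quaternionic. Hence $K$ generates the category of quaternionic objects.
\item The automorphism of $\HH_{\mf t}$ induced by $j$, multiplied by $(-1)^k$ in degree $2k$, equals $\theta$.
}
\end{prop}
\begin{proof}
(a) For $X=0$ we have $\kappa(N)=\beta(0)$. By Proposition \ref{prop:homeo}, $G_c\times\SU(2)$ acts continuously on $\cN\cong\cM_0$ and preserves every orbit. Identify $z\in U(1)$ with $\mathrm{diag}(z^{-1},z)$, and $j$ with $n_0$. Then this action extends that of a maximal compact subgroup of $\bG$.

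As $\SU(2)$ is simply connected, $\mc F$ is equivariant for $G_c\times\SU(2)$. By Deligne's construction, so is $\IC(O,\mc F)$. The connected group $\{(X(\sigma),\sigma):\sigma\in\SU(2)\}$ fixes the solution $X/(1+t)$, which corresponds to $e_X$, and it contains $\tau_X$. So $\tau_X$ acts trivially on the stalk. The case $e_X\in O$ shows that this $\bG$-structure is the one chosen above.\\
(b) The kernel of $\HH_{\mf t}\to\mathrm{End}^*_{G_c}(K_{\mf t})$ is $r\HH_{\mf t}$. The element $j$ acts trivially on the target, because $\SU(2)$ is connected. It also fixes the Chern classes of characters of $G$, and it sends $r$ to $-r$. Now apply Lemma \ref{lem:rigid}.b.
\end{proof}

Let $H$ be connected reductive, and let $\eta:H\times\SL_2(\C)\to G$ be a homomorphism with finite kernel on $H$. We may assume that it maps $H_c\times\SU(2)$ into $G_c$. We regard $\mf h$ as a subalgebra of $\g$, and we let $Y$ be the triple given by $\SL_2(\C)$. Then $\eta$ and $w_Y$ define a homomorphism $\bH\to\bG$. Its image preserves $\mf h$ and the real part of the linear form $\ell=\langle\cdot,f_Y\rangle$, which vanishes on $\mf h$. We define
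\[
\Theta(\cA)=\big(R\Gamma_{\{\re\ell\le0\}}\cA\big)\big|_{\mf h}.
\]
This is the restriction to $\mf h$ of the vanishing cycles of $\cA$ for $\ell$. For $Y=0$ it is just the restriction of $\cA$.

\begin{thm}\label{thm:theta}
If $\cA\in D^b_\bG(\cN)$ is quaternionic, then so is $\Theta(\cA)\in D^b_\bH(\cN\cap\mf h)$.
\end{thm}
\begin{proof}
We may assume that $\cA=\IC(O,\mc F)$. Let $X$ be a triple in $\mf h$, and put $x=e_X$, $S=S_X\subset\g$. The image of $\tau_X\in\bH$ in $\bG$ is $\tau=(n,j)$, where $n=X(n_0)Y(n_0)$.

\emph{Step 1: $\tau$ acts trivially on $H^*(S,\{\re\ell>0\};\cA)$.}
The map $\cM_X\to\cM_0\cong\cN$, $N\mapsto N(\cdot+1)$, is equivariant for the action \eqref{eq:twisted}. Hence the pullback $\mc K$ of $\cA$ along it is $\SU(2)$-equivariant. This map equals $\Ad(g(1))\kappa$. By the uniqueness in Lemma \ref{lem:normal}, both $\kappa$ and $g(1)$ intertwine $n_0$ with $\tau$. So $\mc K\cong\kappa^*\cA$, compatibly with $n_0$ and $\tau$.

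For cyclic $(a,b,c)$ let $U_a=\{m_b+m_c>0\}$, and let $U_+=\{m_1,m_2,m_3>0\}$. These sets are stable under $n_0$, which preserves each $m_a$. By Lemma \ref{lem:flows}.a, we must show that $n_0$ acts trivially on $H^*(\cM_X,U_1;\mc K)$.

We use the following principle. Suppose that $U'\subset U$ are open and forward invariant under a flow along which $\mc K$ is locally constant, and that every point of $U$ eventually enters $U'$. Then restriction $H^*(U,\mc K)\to H^*(U',\mc K)$ is bijective. Indeed, $U$ is the increasing union of the sets of points that enter before time $k$, and for each of these the flow gives a homotopy inverse to the inclusion of $U'$.

Take $U'=\{m_2>0,\ m_3>0,\ m_1+m_3>0\}$. By Lemma \ref{lem:flows}.b, the principle applies to $U'\subset U_1$ with the flow $\varphi^1$, and to $U_+\subset U'$ with the flow $\varphi^2$. By cyclic symmetry we get $n_0$-equivariant isomorphisms
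\[
H^*(\cM_X,U_1;\mc K)\cong H^*(\cM_X,U_+;\mc K)\cong H^*(\cM_X,U_2;\mc K).
\]
But $m_1+m_3=\tr(m_N)-m_2$, so $U_2$ is stable under the circle $\exp(i\R J_2)$. This circle contains $n_0$, which therefore acts trivially.

\emph{Step 2: the directions along the orbit.}
Put $\mf m''=[f_X,\g]\cap\g^{f_Y}$ and $\mf m'=[f_X,[e_Y,\g]]$. Near $x$ we use the coordinates
\[
\mf m''\times\mf m'\times S\to\g,\qquad(\zeta'',\zeta,v)\mapsto\Ad(e^{\zeta''}e^{\zeta})v.
\]
In them $\cA$ is pulled back from $S$, and $\ell$ does not depend on $\zeta''$. As $[v,f_Y]\in\g^{f_X}$ is orthogonal to $\mf m'$, the point $\zeta=0$ is critical for every $v$. The Hessian at $x$ is the nondegenerate form $\langle\zeta,[x,[f_Y,\zeta]]\rangle$. The equivariant Morse lemma with parameters, and the contraction of $S$, give
\begin{equation}\label{eq:morse}
H^*(\Theta(\cA)_x)\cong H^*(S,\{\re\ell>0\};\cA)\otimes\mathrm{or}(\mf m'_+)[-\dim_\R\mf m'_+].
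\end{equation}
Here $\mf m'_+$ is the positive space of the real symmetric operator $D\zeta=[x,[f_Y,\zeta]]^\dagger$, and $\tau$ acts on $\mf m'$ by $\zeta\mapsto-(\Ad(n)\zeta)^\dagger$. It remains to show that $\det(\tau|\mf m'_+)=1$.

Consider an isotypic summand $\Sym^a\otimes\Sym^b\otimes U$ of $\g$, and let $e=\dim U$. It contributes $ab$ weight spaces for $(h_X,h_Y)$ to $\mf m'$, each of dimension $e$. The map $\tau$ preserves them, and $D$ exchanges the weights $(k,l)$ and $(-k-2,2-l)$. For a pair of distinct weights, the positive space is a graph over one of the two. As $\tau$ is conjugate-linear, such a pair contributes $(-1)^e$.

If $ab$ is even, the total is $(-1)^{eab/2}$. This equals $1$, since $U$ is symplectic when $a+b$ is odd. If $ab$ is odd, there is also the weight $(-1,1)$. On it $\Ad(n)$ is a positive multiple of $i^{a+b}\,\ad(x)\,\ad(f_Y)$. So $\tau$ acts on the positive part, which has real dimension $e$, as $(-1)^{(a+b)/2+1}$. The total exponent is then $e(a+1)(b+1)/2$, which is even.
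\end{proof}

\section{Hyperbolic restriction and signatures}
\label{sec:sig}

Fix $h$ and $x=e_X$ as in a real parameter. Write $S=S_X$, $S_2=S\cap\g_2$ and $S_{\ge2}=S\cap\g_{\ge2}$. Let $\bG_0$ be the centralizer of $t_0$ in $\bG$; its neutral component is $G_0\times\C^\times$. Let $\Gamma_x$ be the component group of the stabilizer of $(e_X,f_X)$ in $\bG_0$. It contains $A_x$ with index at most two.

Let $p$ denote the linear projections onto $\g_2$. Hyperbolic restriction is the functor
\begin{equation}\label{eq:braden}
\hyp(\cA)=p_!(\cA|_{\g_{\ge2}})\cong R\Gamma_{\g_2}(\cA|_{\g_{\ge2}})\cong p_*R\Gamma_{\g_{\le2}}(\cA).
\end{equation}
The isomorphisms are due to Braden \cite{Bra}. They hold for any bounded complex that is locally constant along the flow $\exp(\R t_0)$. Indeed, by \cite[Proposition 3.7.5]{KS} we only have to compare sections over $B\setminus\g_{\le2}$ and over $(B\cap\g_{\ge2})\setminus\g_2$, for small boxes $B$ around $v\in\g_2$. The flow identifies both, in the limit, with sections over the compact unit sphere of $v+\g_{>2}$.

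We define $\hyp_S(\cA)=p_!(\cA|_{S_{\ge2}})$ on $S_2$ in the same way. Near $x$, the space $\g_{\ge2}$ is the product of $S_{\ge2}$ and $[f_X,\g]_{\ge0}$. So $\hyp(\cA)|_{S_2}$ and $\hyp_S(\cA)$ agree up to an even shift and a power of $\ep$, neither of which depends on $\cA$.

Every $\tilde\rho\in\Irr(\Gamma_x)$ defines a simple $\bG_0$-equivariant perverse sheaf on $\g_2$, which restricts to a skyscraper on $S_2$. We say that $\tilde\rho$ \emph{occurs} in a complex if this sheaf is a composition factor of one of its perverse cohomology sheaves. Let $\Lambda(\cA)$ be the virtual character of $\Gamma_x$ that counts the skyscrapers in $\sum_k(-1)^k[{}^pH^k\hyp_S(\cA)]$.

Suppose that $\cA$ has a $\bG$-equivariant perfect Hermitian pairing with values in $\omega_\cN[-2n]$, with $n$ even. By Verdier duality and localization, it induces a nondegenerate Hermitian form on the even part of $\LL(\cA)$. For $\gamma\in\Gamma_x$ we let $\tilde\gamma$ act in degree $2k$ as $\ep(\gamma)^k\gamma$. An antiholomorphic $\gamma$ acts on $H^2_T(\mathrm{pt})$ by $-1$, so $\tilde\gamma$ commutes with specialization at $t_0$. It is an isometry, because $n$ and the codimension of $S$ are even. We put
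\[
\sig(\cA)(\gamma)=\tr(\tilde\gamma|\LL^+)-\tr(\tilde\gamma|\LL^-),
\]
for any invariant decomposition of the even part into a positive and a negative subspace.

Let $V\to S$ be projective, with $V$ smooth of pure dimension $n$, and let $V_x$ be the fibre over $x$. Put
\[
I(V)=\mathrm{im}\big(H^*_{V_x}(V)\to H^*(V_x)\big).
\]
By \cite[\S2.1]{dCM}, this is the multiplicity space of the skyscraper at $x$ in the direct image of $\C_V$. Each $I^k$ is a pure Hodge structure of weight $k$. A relatively ample class $\lambda$ satisfies hard Lefschetz around degree $n$, and the Hodge--Riemann relations hold for $\int a\bar b$.

\begin{lem}\label{lem:hodge}
Let a Lie group with finitely many components act on $(V\to S,x)$, by algebraic maps that are holomorphic or antiholomorphic. For antiholomorphic $\gamma$, the signature of $\tilde\gamma$ on the even part of $I(V)$ equals $\sum_k(-1)^k\tr(\gamma|I^k)$.
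\end{lem}
\begin{proof}
By averaging we may assume that $\lambda$ transforms by $\ep$. The map $\gamma$ exchanges the types $(p,q)$ and $(q,p)$. So only the Lefschetz strings starting in a primitive space $P^{p,p}$ contribute to either side. Such a string has length $n-2p+1$, and the traces of $\gamma$ alternate along it. If $n$ is odd, it contributes $0$ to both sides. If $n$ is even, it contributes $\tr(\gamma|P^{p,p})$ to the sum. Only its middle term contributes to the signature. There the form has sign $(-1)^p$, and $\tilde\gamma$ has trace $(-1)^p\tr(\gamma|P^{p,p})$.
\end{proof}

\begin{prop}\label{prop:sig}
Let $\cA=\IC(O,\mc F)$, where $\mc F$ is any $\bG$-equivariant local system with an invariant positive metric.
\enuma{
\item The character of $A_x$ on $\LL(\cA)$ is the restriction of $\Lambda(\cA)$.
\item $\sig(\cA)(\gamma)=\Lambda(\cA)(\gamma)$ for all antiholomorphic $\gamma\in\Gamma_x$.
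\item The skyscraper at $x$ appears in $\hyp_S(\cA)$ only in even perverse degrees.
}
\end{prop}
\begin{proof}
Write $O=\bG/\bG'$ and $\Pi=\pi_0(\bG')$. Normalize $\overline O$ in the finite cover $\bG/\bG'^\circ$, and take a functorial resolution. This gives a projective map $\pi:V\to\overline O$, where $V$ is smooth of even dimension $n=\dim O$ and carries an action of $\bG\times\Pi$. Put $\mc B=\pi_*\C_V$.

\emph{Step 1: (a) and (b) for $\mc B$.} Here we use supertraces in (a), and the group $\Gamma_x\times\Pi$. The variety $V_S=\pi^{-1}(S)$ is smooth. Let $F$ run through the components of $V_S^T$, and let $d_F$ be the number of normal weights that are negative at $t_0$. By localization $\LL(\mc B)=\bigoplus_FI(F)$, with the form $\int_Fa\bar b/e_F$. The specialized Euler class $e_F$ is a real number of sign $(-1)^{d_F}$ plus real classes of positive degree. Scaling the latter to zero gives a path of invariant nondegenerate forms. So the signature is that of $\bigoplus_F(-1)^{d_F}\int_Fa\bar b$.

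On the other hand, $\pi^{-1}(S_{\ge2})$ has an invariant filtration by Bia\l ynicki-Birula cells, which are affine bundles of rank $d_F$ over the $F$. Hence
\[
\Lambda(\mc B)=\sum\nolimits_F\ep^{d_F}\otimes\sum\nolimits_k(-1)^kI^k(F),
\]
where components that are permuted by the group are taken together. This gives (a) for $\mc B$, and with Lemma \ref{lem:hodge} it gives (b).

\emph{Step 2: induction on $O$.} For an orbit $O'\subset\overline O$, consider the space $I$ formed with a Slodowy slice to $O'$. Its graded pieces define equivariant local systems $\mc I^k_{O'}$. By the decomposition theorem
\[
\mc B\cong\bigoplus\nolimits_{O',k}\IC(O',\mc I_{O'}^k)[-k].
\]
We extend $\Lambda$ and $\sig$ additively to virtual local systems, through $\IC$ and positive metrics. Then $\Lambda(\mc B)=\sum_{O'}\Lambda(\mc V_{O'})$, where $\mc V_{O'}=\sum_k(-1)^k\mc I^k_{O'}$.

For the pairing on $\mc B$, the perverse truncation ${}^p\tau_{<n}\mc B$ is isotropic, with orthogonal ${}^p\tau_{\le n}\mc B$. So only ${}^pH^n(\mc B)$ contributes to the signature. It consists of the terms with $k=n-\dim O'$, and the pairing on these is given by the intersection form on $I^k$. Hence $\sig(\mc B)=\sum_{O'}\sig(\mc W_{O'})$, where $\mc W_{O'}$ is the equivariant signature of $I$ for the twisted action.

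By Lemma \ref{lem:hodge}, the characters of $\mc V_{O'}$ and $\mc W_{O'}$ agree on antiholomorphic elements. So their difference is fixed by $\otimes\,\ep$, while $\otimes\,\ep$ changes the sign of $\Lambda(\cdot)(\gamma)$ for antiholomorphic $\gamma$. Thus $\Lambda(\mc V_{O'})(\gamma)=\Lambda(\mc W_{O'})(\gamma)$, and Step 1 yields
\[
\sum\nolimits_{O'}(\sig-\Lambda)(\mc W_{O'})(\gamma)=0.
\]
This holds separately for each $\Pi$-isotypic part. The terms with $O'\ne O$ vanish by induction, and $\mc W_O$ is the regular representation of $\Pi$. This proves (b). Part (a) follows in the same way, since $\LL(\cA)$ is even.

\emph{Step 3: parity.} The stalk at $x$ of the $T$-equivariant version of $\hyp_S(\mc B)$ is filtered by free $H_T^*(\mathrm{pt})$-modules, one for each cell. By localization its generic rank is the sum of their ranks. So the connecting maps vanish and its cohomology is free. The same then holds for the summand $\cA$. For $\cA$ this free module is generically isomorphic to $H^*_T(\cA_x)$, which is even. Hence the stalk of $\hyp_S(\cA)$ at $x$ is even. As $\hyp_S(\cA)$ is a direct sum of shifted simple perverse sheaves \cite[Theorems 2 and 8]{Bra}, (c) follows.
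\end{proof}

The proposition also holds for $K$. Namely, a shift by $[-2d]$ multiplies an antiholomorphic $\tilde\gamma$ by $(-1)^d$, and this is compensated by the sign $(-1)^d$ of the pairing. By Proposition \ref{prop:quat}.a, a representation of $\Gamma_x$ occurs in $\hyp(K)$ as soon as it occurs in $\hyp(\cA)$ for some quaternionic $\cA$.

\begin{thm}\label{thm:crit}
The module $L=L(h,x,\rho)$ fails to be unitary if and only if there is a $\tilde\rho\in\Irr(\Gamma_x)$, containing $\rho$, such that both $\tilde\rho$ and $\tilde\rho\otimes\ep$ occur in $\hyp(K)$.
\end{thm}
\begin{proof}
We may use $\hyp_S$ instead of $\hyp$. By Proposition \ref{prop:sig}.c, $\Lambda(K)$ is the sum of the representations that occur. By part (a) it contains $\rho$ with multiplicity $\dim L>0$. The module $L$ has a nondegenerate $\bullet$-invariant form $(\,,)$.

Suppose that no antiholomorphic element of $\Gamma_x$ fixes $\rho$. Then the unique $\tilde\rho$ containing $\rho$ occurs, and $\tilde\rho\cong\tilde\rho\otimes\ep$. By Proposition \ref{prop:quat}.b, the twist of $L$ by $\theta$ is the module whose parameter is the transform of $(h,x,\rho)$ under $j$. This parameter is not conjugate to $(h,x,\rho)$. So $L$ has no nonzero $*$-invariant form.

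In the remaining case $\rho$ has two extensions $\tilde\rho$ and $\tilde\rho\otimes\ep$. Let $m^+$ and $m^-$ be their multiplicities in $\Lambda(K)$, so that $m^++m^-=\dim L$. For antiholomorphic $\gamma$, the map
\[
\vartheta:L\to L,\qquad a\mapsto\tilde\gamma\circ a\circ\tilde\rho(\gamma)^{-1}
\]
is an isometric involution that does not depend on $\gamma$. By Proposition \ref{prop:quat}.b it is $\theta$-semilinear. Hence $(a,\vartheta b)$ is a nondegenerate $*$-invariant Hermitian form on $L$. Let $s$ be its signature.

On the antiholomorphic coset, the $\rho$-isotypic parts of $\sig(K)$ and $\Lambda(K)$ are $s\cdot\tr\,\tilde\rho$ and $(m^+-m^-)\tr\,\tilde\rho$. The functions $\tr\,\tilde\rho$ on this coset, for distinct $\rho$, are nonzero and orthogonal. So Proposition \ref{prop:sig}.b gives $s=m^+-m^-$. An invariant form on $L$ is unique up to a real scalar. Hence $L$ is unitary if and only if $m^+m^-=0$.
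\end{proof}

\begin{cor}\label{cor:sign}
\enuma{
\item If $h=h_X$, then $L(h,x,\rho)$ is unitary.
\item Suppose that $L(h,x,\rho)$ is unitary. Then $\Gamma_x=A_x\times\langle\gamma\rangle$, where $\gamma$ is represented by $g\tau_X$ with $g\in Z(X)^\circ$, and $\gamma$ does not depend on $\rho$. Moreover $\gamma$ acts trivially on every $\tilde\rho\supset\rho$ that occurs in $\hyp_S$ of a quaternionic complex.
}
\end{cor}
\begin{proof}
(a) Here $S_{\ge2}=\{x\}$, so $\hyp_S(K)=K_x$. The element $\tau_X\in\Gamma_x$ acts trivially on it.\\
(b) Let $\cA$ be the extension by zero of the quaternionic local system on $Gx$ with stalk $\C[A(x)]$. As $S\cap Gx=\{x\}$, we have $\hyp_S(\cA)=\C[A(x)]$. The group $\Gamma_x$ acts on it through the homomorphism $\Gamma_x\to A(x)$ that sends $g\tau_X$ to $g$. This is injective on $A_x$, because centralizers of tori in $Z(X)^\circ$ are connected. If it were injective on $\Gamma_x$, then all of $\Irr(\Gamma_x)$ would occur, contrary to Theorem \ref{thm:crit}. So its kernel is generated by an antiholomorphic element $\gamma$. The extension of $\rho$ which is trivial on $\gamma$ occurs in $\hyp_S(\cA)$. By Theorem \ref{thm:crit}, the other extension never occurs.
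\end{proof}

\section{Functoriality for complex groups}
\label{sec:funct}

Let $\eta:H\times\SL_2(\C)\to G$, $Y$ and $\ell$ be as in Section \ref{sec:quat}. Let $(h',x,\rho')$ be a real parameter for $H$, with $x=e_X$. We grade $\g$ by $h=h'+h_Y$. Then $f_Y\in\g_{-2}$, the induced grading of $\mf h$ is the one by $h'$, and $\bH_0$ maps to $\bG_0$. The formula for $\Theta$ also defines a functor from $\bG_0$-equivariant complexes on $\g_2$ to $\bH_0$-equivariant complexes on $\mf h_2$, and likewise for $G_0$ and $H_0$.

\begin{defn}\label{def:lift}
Let $P$ be a simple $G_0$-equivariant perverse sheaf on $\g_2$. The corresponding $\HH(G)$-module is a \emph{lift} of $L(h',x,\rho')$ if $\IC(H_0x,\rho')$ is a composition factor of a perverse cohomology sheaf of $\Theta(P)$.
\end{defn}

Let $\mf q$ be the orthogonal complement of $\mf h$ in $\g$. We write $b(\eta,x)$ for the largest eigenvalue of $h$ on $\mf q^{f_X}\cap\mf q^{f_Y}$, or $-\infty$ if this space is zero.

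\begin{thm}\label{thm:main}
\enuma{
\item Suppose that $b(\eta,x)<2$. If $L(h',x,\rho')$ is unitary, then all its lifts are unitary.
\item Suppose that $Y=0$ and $b(\eta,x)<0$. If $L(h',x,\rho')$ has a lift and all its lifts are unitary, then it is unitary.
}
\end{thm}

The hypothesis enters through the next result.

\begin{lem}\label{lem:commute}
Suppose that $b(\eta,x)<2$. The following hold near $x\in\mf h_2$, equivariantly for a maximal compact subgroup of the stabilizer of $(e_X,f_X)$ in $\bH_0$.
\enuma{
\item On $G_0$-equivariant perverse sheaves, $\Theta$ is exact up to a shift.
\item There is a $d\ge0$ such that $\Theta(\hyp_G\cA)\cong\hyp_H(\Theta\cA)\otimes\ep^d[-2d]$ for all $\cA\in D^b_\bG(\cN)$.
}
\end{lem}
\begin{proof}
Let $\mf c=\g^{f_Y}=\mf h\oplus\mf q^{f_Y}$, a graded subalgebra on which $\ell$ vanishes. Put $\mf v=[f_X,\mf q^{f_Y}]_{\ge0}$. The hypothesis says that $\ad(x)$ maps $\mf v$ bijectively onto $(\mf q^{f_Y})_{\ge2}$. Hence
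\begin{equation}\label{eq:chart}
\mf v\times\mf h_{\ge2}\to\mf c_{\ge2},\qquad(\zeta,v)\mapsto\Ad(e^\zeta)v
\end{equation}
is an isomorphism near $(0,x)$. It matches $\mf v_0\times\mf h_2$ with $\mf c_2$.

Write $\Phi(\cA)$ for the restriction of $R\Gamma_{\{\re\ell\le0\}}\cA$ to $\{\ell=0\}$. The singular support of an equivariant complex consists of commuting pairs. So $\Phi(\cA)$ is supported on $\mf c$, and it is equivariant for the centralizer of $f_Y$. The same applies on $\g_2$.

(a) The functor $\Phi$ preserves perversity \cite[Corollary 10.3.13]{KS}. In the chart \eqref{eq:chart}, $\Phi(P)$ is constant along $\mf v_0$. So its restriction to $\mf h_2$ is perverse up to a fixed shift.\\
(b) The form $\ell$ factors through the projection onto $\g_2$. By the third expression in \eqref{eq:braden}, $\hyp_G$ commutes with $R\Gamma_{\{\re\ell\le0\}}$. By the first it commutes with restriction to $\{\ell=0\}$. So
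\[
\Phi(\hyp_G\cA)\cong\hyp_G(\Phi\cA)\cong R\Gamma_{\mf c_2}\big(\Phi(\cA)|_{\mf c_{\ge2}}\big).
\]
In the chart \eqref{eq:chart}, $\Phi(\cA)$ is the pullback of $\Theta(\cA)$. The claim follows, with $d=\dim\mf v_{>0}$.
\end{proof}

For $Y=0$, the chart shows that $\mf h_2$ is transversal to the $G_0$-orbits near $x$. In that case the lifts of $L(h',x,\rho')$ are therefore the $L(h,x,\rho)$ such that the pullback of $\rho$ contains $\rho'$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
(a) Suppose that the lift given by $P$ is not unitary. By Theorem \ref{thm:crit}, there is a simple $\bG_0$-equivariant perverse sheaf $\tilde P$, containing $P$, such that both $\tilde P$ and $\tilde P\otimes\ep$ occur in $\hyp_G(K)$. By the definition of a lift, some $\tilde\rho'$ containing $\rho'$ occurs at $x$ in $\Theta(\tilde P)$. By Lemma \ref{lem:commute}.a, both $\tilde\rho'$ and $\tilde\rho'\otimes\ep$ occur in $\Theta(\hyp_GK)$. By Lemma \ref{lem:commute}.b, both occur in $\hyp_H(\Theta K)$. But $\Theta K$ is quaternionic by Theorem \ref{thm:theta}. So Theorem \ref{thm:crit}, applied to $H$, shows that $L(h',x,\rho')$ is not unitary.

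(b) As there is a lift, $\rho'$ is trivial on the kernel of $\eta$. So we may assume that $H\subset G$. Let $S\subset\g$ and $S'\subset\mf h$ be the slices at $x$. The hypothesis gives $S_{\ge2}=S'_{\ge2}$, and hence
\begin{equation}\label{eq:same}
\hyp_S(\cA)=\hyp_{S'}(\cA|_{\mf h}).
\end{equation}

We claim that $A_H(x')\to A_G(x')$ is injective for every nilpotent $x'\in S'_{\ge2}$. By duality, the hypothesis says that $\ad(x)$ is injective on $\mf q_k$ for $k\le0$. The same holds for the component of $x'$ in degree $2$, since the closure of its $H_0$-orbit contains $x$. A look at lowest order terms shows that $\mf q^{x'}\subset\mf q_{>0}$, which is isotropic. The centralizer in $\mf q$ of an $\mf{sl}_2\subset\mf h$ through $x'$ is a nondegenerate subspace of $\mf q^{x'}$, so it is zero. Thus this $\mf{sl}_2$ has the same connected centralizer in $H$ and in $G$, which proves the claim.

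In particular $Z_H(X)^\circ=Z_G(X)^\circ$. So the element $\gamma$ that Corollary \ref{cor:sign}.b provides for the lifts comes from $\bH_0$. By Theorem \ref{thm:crit}, it suffices to prove the following: $\gamma$ acts trivially on every extension of $\rho'$ that occurs in $\hyp_{S'}(\cA')$, for $\cA'$ quaternionic. We may assume that $\cA'$ is the extension by zero of an irreducible local system $\mc F'$ on an orbit $Hx'$. We may also assume that $x'\in S'_{\ge2}$, for otherwise $\hyp_{S'}(\cA')=0$.

By the claim, $\mc F'$ is a summand of the restriction of a quaternionic local system on $Gx'$. Let $\cA$ be the extension by zero of the latter. The orbit $Hx'$ is open and closed in $Gx'\cap\mf h$, because $[\g,v]\cap\mf h=[\mf h,v]$ for all $v\in\mf h$. So $\cA'$ is a direct summand of $\cA|_{\mf h}$. By \eqref{eq:same}, an extension of $\rho'$ that occurs in $\hyp_{S'}(\cA')$ lies in some $\tilde\rho$ that occurs in $\hyp_S(\cA)$. Here $\tilde\rho$ contains a $\rho$ which defines a lift. By Corollary \ref{cor:sign}.b, $\gamma$ acts trivially on it.
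\end{proof}

The next result shows that lifts exist in abundance when $Y\neq0$.

\begin{prop}\label{prop:lifts}
\enuma{
\item Every $L(h,x,\rho)$ is a lift of some $L(h',x,\rho')$.
\item Suppose that $h'=h_X$. Then $P$ defines a lift of some $L(h',x,\rho')$ if and only if its characteristic cycle contains the conormal bundle of $G_0x$.
}
\end{prop}
\begin{proof}
We apply the argument for \eqref{eq:morse} on $\g_2$, with the parts of $\mf m'$ and $\mf m''$ in degree $0$. It shows that the stalk of $\Theta(P)$ at $x$ equals $H^*(S_2,\{\re\ell>0\};P)$, up to a line and a shift.

(a) If $P$ is attached to the orbit $G_0x$, this is the stalk of $P$, which is nonzero. Near $x$ the complex $\Theta(P)$ is supported on $G_0x\cap\mf h_2$, in which $H_0x$ is open.\\
(b) Now $H_0x$ is open in $\mf h_2$, so $P$ defines a lift exactly when this stalk is nonzero. The stabilizer of $(x,f_Y)$ in $\g_0$ has one dimension for each summand $\Sym^a\otimes\Sym^a$ of $\g$. So its dimension is $\dim\g_0-\dim\g_2$, and $(x,f_Y)$ has an open orbit in the conormal bundle. The above cohomology is thus the normal Morse group at a generic covector. Its dimension is the multiplicity of the conormal bundle in the characteristic cycle.
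\end{proof}

Let $X$ and $Y$ be commuting triples in $\g$, with connected centralizer $Z$, and write $\g=\bigoplus\Sym^a\otimes\Sym^b\otimes U_{ab}$. Take $H=\SL_2(\C)\times Z$, where the first factor maps to $G$ by $X$ and is omitted if $X=0$. By a lift of an $\HH(Z)$-module $M$ we mean a lift of $\delta\boxtimes M$, where $\delta$ is a module for $\HH(\SL_2(\C))$ whose parameter is given by the identity triple.

\begin{cor}\label{cor:compl}
Let $M$ be an irreducible $\HH(Z)$-module with a real parameter $(\nu,x',\rho')$.
\enuma{
\item Suppose that the eigenvalues of $\nu$ on $U_{ab}$ are smaller than $a+b+2$, for all $(a,b)\ne(0,0)$. If $M$ is unitary, then so are all its lifts.
\item In the setting of \textup{(a)}, let $M$ be unitary with $x'=0$. Then $L(h_X+h_Y+\nu,e_X,\rho)$ is unitary for every $\rho$. For $\nu=0$ all members of the microlocal packet of $(X,Y)$ are unitary.
\item Suppose that $Y=0$ and that the eigenvalues of $\nu$ on $U_{a0}$ are smaller than $a$, for all $a>0$. If $M$ has a lift, then $M$ is unitary if and only if all its lifts are.
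}
\end{cor}
\begin{proof}
The modules $\delta$ are unitary by Corollary \ref{cor:sign}.a. The hypotheses of (a) and (c) imply $b(\eta,e_X)<2$ and $b(\eta,e_X)<0$, respectively. These inequalities express that $\ad(e_X)$ is surjective onto certain graded pieces of $\mf q^{f_Y}$. That is an open condition, and $e_X$ lies in the closure of $H_0(e_X+x')$. So they also hold at $e_X+x'$. Now apply Theorem \ref{thm:main} and Proposition \ref{prop:lifts}.
\end{proof}

\begin{ex}
Let $\g$ be symplectic or orthogonal. Then $Z$ is isogenous to a product of symplectic and orthogonal groups, acting on the multiplicity spaces in the standard representation. Each $U_{ab}$ is built from tensor products of two such spaces, which have opposite types when $a+b$ is odd. So the bound in Corollary \ref{cor:compl}.a holds if the eigenvalues of $\nu$ are smaller than $1$ on the symplectic spaces and smaller than $2$ on the orthogonal ones. By \cite{Bar,LMT}, this is the case for all irreducible unitary spherical principal series of $\HH(Z)$. Thus this entire generic unitary dual of $Z$ yields complementary series for the Arthur packet.
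\end{ex}

\section{Unitary Langlands parameters}
\label{sec:padic}

We return to the setting of Theorem \ref{thm:A}. Let $\phi$ be an unramified L-parameter for $\mc H$, and write $\phi(\Fr)=\varsigma\cdot\|\Fr\|^{\nu/2}$ for its polar decomposition, with $\varsigma$ elliptic and $\nu$ hyperbolic. The group $H=Z_{\mc H^\vee}(\varsigma)$ is connected, because $\mc H^\vee$ is simply connected. After conjugation, $\phi|_{\SL_2(\C)}$ is a triple $X$ in $\mf h$. An enhancement $\rho'$ of $\phi$ is then the same as a real parameter $(h_X+\nu,e_X,\rho')$ for $H$.

Lusztig \cite{Lus4} constructed $\pi(\phi,\rho')$ from $L(h_X+\nu,e_X,\rho')$, through a type, its affine Hecke algebra and the reduction to a graded Hecke algebra. Each of these steps preserves and reflects unitarity. For the Iwahori-spherical representations of split groups this is due to Barbasch and Moy \cite{BM1,BM2}. For all unipotent representations of simple adjoint groups it is due to Barbasch and Ciubotaru \cite[Theorem 1.2.1, \S2 and \S5]{BC2}. Thus
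\begin{equation}\label{eq:transfer}
\pi(\phi,\rho')\text{ is unitary}\quad\Longleftrightarrow\quad L(h_X+\nu,e_X,\rho')\text{ is unitary.}
\end{equation}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
The element $\eta(\varsigma)$ is elliptic, since $\eta$ is bounded on $\mathbf W_F$. Put $G=Z_{\mc G^\vee}(\eta(\varsigma))$. Then $\eta$ restricts to a homomorphism $H\times\SL_2(\C)\to G$, and $\g_2$ is the variety of L-parameters for $\mc G$ with the infinitesimal parameter determined by $\phi$ and $\eta$. The lifts of $\pi(\phi,\rho')$ are the representations that correspond to the lifts of its module.

Consider a constituent $\chi\boxtimes\Sym^a$ of $U_b\circ\phi$. It contributes $L(s+(a+b)/2,\chi)$ to $L(s,\phi,\eta)$. This has a real pole only if $\chi=\|\cdot\|^{-t}$ with $t\in\R$, that is, only if the constituent lies in $\mf q$. The pole is then at $s=t-(a+b)/2$. As $\mf q$ is self-dual, the real poles are exactly the halves of the eigenvalues of $h$ on $\mf q^{f_X}\cap\mf q^{f_Y}$. So the two hypotheses in Theorem \ref{thm:A} are $b(\eta,e_X)<2$ and $b(\eta,e_X)<0$. Now Theorem \ref{thm:A} follows from Theorem \ref{thm:main} and \eqref{eq:transfer}, applied to $\mc H$ and to $\mc G$. Theorem \ref{thm:B} follows from Corollary \ref{cor:compl}.a and \eqref{eq:transfer}, with $G$ the centralizer of $\psi(\mathbf W_F)$.
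\end{proof}

Finally we allow ramification. Let $\mc H$ and $\mc G$ be arbitrary connected semisimple $F$-groups, and let $\eta$ be an L-homomorphism as before, but possibly ramified. Write $\phi|_{\mathbf W_F}=\phi_b\cdot\|\cdot\|^{\nu/2}$ with $\phi_b$ bounded, and let $H=Z^1_{\mc H^\vee_{\mathrm{sc}}}(\phi_b(\mathbf W_F))$ be the group from \cite{AMS1}. It may be disconnected.

To $(\phi,\rho')$ one attaches an irreducible module $M(\phi,\rho')$ of an algebra $\HH_{\mf t}\rtimes\C[\mf R,\natural]$ \cite{AMS2,AMS3}. Here $\mf t$ is a cuspidal support for $H^\circ$, and $\mf R$ is a finite group of diagram automorphisms. We take the cocycle $\natural$ with values of modulus one, and we extend $*$ so that the standard basis of $\C[\mf R,\natural]$ consists of unitaries. We call one enhanced L-parameter a lift of another if this holds, in the sense of Definition \ref{def:lift}, for some constituents of their restrictions to the neutral components.

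\begin{prop}\label{prop:ram}
Theorem \ref{thm:A} holds for arbitrary enhanced L-parameters, with the modules $M(\phi,\rho')$ in place of the representations $\pi(\phi,\rho')$.
\end{prop}
\begin{proof}
By \cite[\S3--4]{AMS2}, the restriction of $M(\phi,\rho')$ to $\HH_{\mf t}$ is a direct sum of conjugates of $L(h_X+\nu,e_X,\rho^\circ)$, where $\rho^\circ$ is a constituent of the restriction of $\rho'$. Conjugation by $H$ preserves unitarity. A positive $\HH_{\mf t}$-invariant form can be averaged over $\mf R$. So $M(\phi,\rho')$ is unitary if and only if $L(h_X+\nu,e_X,\rho^\circ)$ is, for one or equivalently for every $\rho^\circ$. The same holds for $\mc G$. Real poles of $L(s,\phi,\eta)$ come only from the $\phi_b(\mathbf W_F)$-invariants, and they are computed as above. It remains to apply Theorem \ref{thm:main} to $H^\circ\times\SL_2(\C)\to G^\circ$.
\end{proof}

\begin{thebibliography}{CFMMX}

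\bibitem[ABV]{ABV} J. Adams, D. Barbasch, D. Vogan, \emph{The Langlands classification and irreducible characters for real reductive groups}, Progr. Math. 104, 1992.

\bibitem[AIMV]{AIMV} J. Adams, A. Ionov, L. Mason-Brown, D. Vogan, The unitarity of Arthur packets for real reductive groups, arXiv:2606.01609.

\bibitem[ALTV]{ALTV} J. Adams, M. van Leeuwen, P. Trapa, D. Vogan, \emph{Unitary representations of real reductive groups}, Ast\'erisque 417, 2020.

\bibitem[Art1]{Art1} J. Arthur, Unipotent automorphic representations: conjectures, Ast\'erisque 171--172 (1989).

\bibitem[Art2]{Art2} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.

\bibitem[AtBi]{AtBi} M. Atiyah, R. Bielawski, Nahm's equations, configuration spaces and flag manifolds, Bull. Braz. Math. Soc. 33 (2002).

\bibitem[AtMi]{AtMi} H. Atobe, A. M\'inguez, Unitary dual of $p$-adic split $\mathrm{SO}_{2n+1}$ and $\mathrm{Sp}_{2n}$: the good parity case (and slightly beyond), preprint.

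\bibitem[AMS1]{AMS1} A.-M. Aubert, A. Moussaoui, M. Solleveld, Generalizations of the Springer correspondence and cuspidal Langlands parameters, Manuscripta Math. 157 (2018).

\bibitem[AMS2]{AMS2} A.-M. Aubert, A. Moussaoui, M. Solleveld, Graded Hecke algebras for disconnected reductive groups, in \emph{Geometric aspects of the trace formula}, Springer, 2018.

\bibitem[AMS3]{AMS3} A.-M. Aubert, A. Moussaoui, M. Solleveld, Affine Hecke algebras for Langlands parameters, arXiv:1701.03593.

\bibitem[Bar]{Bar} D. Barbasch, The unitary spherical spectrum for split classical groups, J. Inst. Math. Jussieu 9 (2010).

\bibitem[BC1]{BC1} D. Barbasch, D. Ciubotaru, Whittaker unitary dual of affine graded Hecke algebras of type E, Compos. Math. 145 (2009).

\bibitem[BC2]{BC2} D. Barbasch, D. Ciubotaru, Unitary equivalences for reductive $p$-adic groups, Amer. J. Math. 135 (2013); arXiv:0909.5241.

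\bibitem[BC3]{BC3} D. Barbasch, D. Ciubotaru, Hermitian forms for affine Hecke algebras, arXiv:1312.3316.

\bibitem[BM1]{BM1} D. Barbasch, A. Moy, A unitarity criterion for $p$-adic groups, Invent. Math. 98 (1989).

\bibitem[BM2]{BM2} D. Barbasch, A. Moy, Reduction to real infinitesimal character in affine Hecke algebras, J. Amer. Math. Soc. 6 (1993).

\bibitem[Bra]{Bra} T. Braden, Hyperbolic localization of intersection cohomology, Transform. Groups 8 (2003).

\bibitem[dCM]{dCM} M. de Cataldo, L. Migliorini, The Hodge theory of algebraic maps, Ann. Sci. \'Ec. Norm. Sup. 38 (2005).

\bibitem[Ciu]{Ciu} D. Ciubotaru, The unitary $I$-spherical dual for split $p$-adic groups of type $F_4$, Represent. Theory 9 (2005).

\bibitem[CO]{CO} D. Ciubotaru, E. Okada, Microlocal Arthur packets as a quasi-canonical basis of stable distributions, arXiv:2610.16931.

\bibitem[CFMMX]{CFMMX} C. Cunningham, A. Fiori, A. Moussaoui, J. Mracek, B. Xu, \emph{Arthur packets for $p$-adic groups by way of microlocal vanishing cycles of perverse sheaves, with examples}, Mem. Amer. Math. Soc. 276, 2022.

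\bibitem[CHL+]{CHL} C. Cunningham, A. Hazeltine, B. Liu, C.-H. Lo, M. Ray, B. Xu, J. Sch\"urmann, Geometrization of Kottwitz--Shelstad transfer and Vogan's conjecture on local Arthur packets, arXiv:2611.03342.

\bibitem[DaVi]{DaVi} D. Davis, K. Vilonen, Unitary representations of real groups and localization theory for Hodge modules, arXiv:2309.13215.

\bibitem[Don]{Don} S. Donaldson, Nahm's equations and the classification of monopoles, Comm. Math. Phys. 96 (1984).

\bibitem[GaGi]{GaGi} W. L. Gan, V. Ginzburg, Quantization of Slodowy slices, Int. Math. Res. Not. (2002).

\bibitem[KS]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[Kro]{Kro} P. Kronheimer, Instantons and the geometry of the nilpotent variety, J. Differential Geom. 32 (1990).

\bibitem[LMT]{LMT} E. Lapid, G. Mui\'c, M. Tadi\'c, On the generic unitary dual of quasisplit classical groups, Int. Math. Res. Not. (2004).

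\bibitem[Lus1]{Lus1} G. Lusztig, Intersection cohomology complexes on a reductive group, Invent. Math. 75 (1984).

\bibitem[Lus2]{Lus2} G. Lusztig, Character sheaves V, Adv. Math. 61 (1986).

\bibitem[Lus3]{Lus3} G. Lusztig, Cuspidal local systems and graded Hecke algebras I, Publ. Math. IH\'ES 67 (1988); II, CMS Conf. Proc. 16 (1995).

\bibitem[Lus4]{Lus4} G. Lusztig, Classification of unipotent representations of simple $p$-adic groups, Int. Math. Res. Not. (1995); II, Represent. Theory 6 (2002).

\bibitem[Sai]{Sai} M. Saito, Modules de Hodge polarisables, Publ. RIMS 24 (1988).

\bibitem[Sol1]{Sol1} M. Solleveld, Graded Hecke algebras and equivariant constructible sheaves on the nilpotent cone, arXiv:2205.07490.

\bibitem[Sol2]{Sol2} M. Solleveld, Graded Hecke algebras, constructible sheaves and the $p$-adic Kazhdan--Lusztig conjecture, arXiv:2106.03196.

\bibitem[Vog1]{Vog1} D. Vogan, Unitarizability of certain series of representations, Ann. of Math. 120 (1984).

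\bibitem[Vog2]{Vog2} D. Vogan, The local Langlands conjecture, Contemp. Math. 145 (1993).

\end{thebibliography}

\end{document}
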